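\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\Bin}{\operatorname{Bin}}
\title{Space-Optimal Algorithms for Spanning Forests in Dynamic Streams\\ with Any Number of Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the space needed to compute a spanning forest of a $v$-vertex simple graph from a stream of edge insertions and deletions, for every number of passes. With one pass, the AGM sketch and the lower bound of Nelson and Yu give $\Theta(v\log^3v)$ bits. We prove that the optimal space is
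\[
 \Theta(v\log^2v\,\log\log v)\ \text{bits with two passes},\qquad
 \Theta(v\log v)\ \text{bits with three or more passes},
\]
for every failure probability between inverse polynomial and $1/4$. Three passes are therefore necessary and sufficient to remove the entire space cost of deletions. The main result is the two-pass lower bound, which is tight including its doubly logarithmic factor and holds for arbitrary nonlinear algorithms. The matching algorithms run in polynomial time and build on a recent sampling theorem of Chen and Chen.
\end{abstract}

\section{Introduction}

A spanning forest records the connected components of a graph and certifies them with original edges. On $v$ vertices it occupies $O(v\log v)$ bits. When edges are only inserted, it can be maintained in that much memory. When edges may also be deleted, an algorithm cannot know in advance which edges will be needed, and it must remember more than its answer.

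We work with \emph{legal dynamic graph streams}. The graph starts empty on $v$ labeled vertices, each insertion adds an absent edge, and each deletion removes a present edge. A $p$-pass algorithm reads the same stream $p$ times and must then return a spanning forest of the final graph, with failure probability at most $\delta$.

\subsection{Prior algorithms, space lower bounds, and the unresolved role of additional passes}

The sketch of Ahn, Guha, and McGregor (AGM) solves the problem in one pass with $O(v\log^3v)$ bits and inverse-polynomial error~\cite{AGM}. Nelson and Yu prove that $\Omega(v\log^3v)$ bits are necessary in one pass, even at constant error~\cite{NY}. Chao, Cen, Ma, and Wang extend this characterization to every failure probability, and determine the savings under a promise on the number of missing edges~\cite{CCMW}. Independently, Cheung et al.\ characterize streams with a bounded number of deletions~\cite{CHHLT}.

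All of these results concern one pass. Their lower bounds query vertices of unknown degree, and a single pass of counting removes that uncertainty. To our knowledge, no lower bound above $v\log v$ was known for two passes. This leaves the following question:
\begin{quote}
How much of the $\log^2v$ overhead caused by deletions survives when the stream can be read again, and how many passes are needed to eliminate it?
\end{quote}

\subsection{Optimal space for every number of passes}

The following two theorems answer both parts.

\begin{theorem}[Space lower bound for two passes]\label{thm:lower}
Every two-pass algorithm that returns a spanning forest with failure probability at most $1/4$ on all legal dynamic graph streams uses
\[
 \Omega(v\log^2v\,\log\log v)
\]
bits. This holds for nonlinear algorithms with unbounded computation and free random bits, on streams in which each edge is inserted at most once.
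\end{theorem}

\begin{theorem}[Space-optimal algorithms]\label{thm:upper}
Fix $c>0$. A spanning forest can be computed with failure probability at most $v^{-c}$, in polynomial time per update and per pass boundary,
\begin{enumerate}
\item in two passes with $O(v\log^2v\,\log\log v)$ bits;
\item in three passes with $O(v\log v)$ bits.
\end{enumerate}
\end{theorem}

\begin{corollary}[The complete pass--space tradeoff]\label{cor:main}
Fix $c>0$ and let $v^{-c}\le\delta\le1/4$. The optimal space with $p$ passes is
\[
 \begin{cases}
 \Theta(v\log^3v),&p=1,\\
 \Theta(v\log^2v\,\log\log v),&p=2,\\
 \Theta(v\log v),&p\ge3.
 \end{cases}
\]
\end{corollary}
\begin{proof}
The first line is due to~\cite{AGM,NY}. For the lower bound in the last line, insert a uniformly random labeled tree and fix the best random string. The final state must identify at least three quarters of the $v^{v-2}$ trees. The remaining bounds are Theorems~\ref{thm:lower} and~\ref{thm:upper}.
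\end{proof}

The three-pass algorithm also decides connectivity. Zhang proves that this decision problem needs $\Omega(v\log v)$ bits for every constant number of passes~\cite{Zhang}. Its space complexity in dynamic streams is therefore $\Theta(v\log v)$ for each constant $p\ge3$. Theorem~\ref{thm:lower} uses the output edges, and we do not determine the two-pass complexity of the decision problem.

\subsection{Model conventions and organization}

Space is worst-case memory in bits, and the forest is produced from the final memory state. The algorithms are charged for their seeds and workspace. Streams are fixed independently of the algorithm's coins. Logarithms are binary unless written $\ln$, and $v$ is sufficiently large. An \emph{$\epsilon$-sample} of a set keeps each element independently with probability $\epsilon$.

Section~\ref{sec:overview} explains the ideas. Section~\ref{sec:upper} presents the algorithms, and Section~\ref{sec:lower} proves the lower bound. Appendix~\ref{sec:prior} compares the techniques with earlier work.

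\section{Technical Overview: Algorithm Design and Matching Space Lower Bound}\label{sec:overview}

\subsection{Algorithm design: two random neighbors and one finishing pass}

Suppose that all but a $1/\operatorname{polylog}v$ fraction of the vertices know two random neighbors. The resulting components are then so well connected that one further pass of $O(v\log v)$ bits finishes the computation.

The remaining task is to sample neighbors. In one pass, a sampler costs $O(\log^2v)$ bits and fails with constant probability, so $O(\log\log v)$ copies per vertex suffice. With two passes for sampling, the first locates a small nonempty sample of each neighborhood, and the second recovers all these samples together.

\subsection{Matching space lower bound for arbitrary algorithms}

The hard graph has $\Theta(v)$ row vertices, each attached to one of two hidden clusters. A few \emph{special} rows also have an unknown number of edges to the opposite cluster, and the forest must contain one of these edges. The proof has three parts.

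\paragraph{The first pass leaves many rows unresolved.}
With $o(\log^2v\log\log v)$ bits per row, the first pass misidentifies the cluster of at least a $1/\sqrt{\log v}$ fraction of the rows. For one row this follows from Yu's lower bound for the decision version of universal relation~\cite{Yu}. A direct sum is not immediate, because all rows are correlated through the clusters. We add hidden dummy rows and place the clusters on a small hidden set of columns. Each row then has only its share of the memory, and sketches of the cluster columns carry negligible information per row.

\paragraph{An unresolved row may be special.}
If the cluster of a row is uncertain, a few of its edges could equally well be the cross edges of a special row attached to the other cluster. We show that this alternative explanation exists for all but a polynomially small fraction of the choices of those edges.

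\paragraph{The second pass pays for every unresolved row.}
Since there are polynomially many special rows, the algorithm must find a cross edge in almost every such explanation. An encoding argument then extracts $\Omega(\log^3v)$ bits from each unresolved row. The total is $\Omega(v\log^{2.5}v)$, contradicting the assumed space.

\section{Space-Optimal Algorithms with Two and Three Passes}\label{sec:upper}

Let $G$ be the final graph and put $\Lambda=\lceil\log v\rceil$. Both algorithms count all degrees in their first pass. We use two standard tools.
\begin{itemize}
\item A binary vector of length $\operatorname{poly}(v)$ and weight $O(v)$ is recovered from a BCH syndrome of $O(v\log v)$ bits, in polynomial time and the same space.
\item For a stored family of $k$ disjoint vertex sets, the AGM sketch returns a spanning forest of the multigraph between these sets, with original edge names. It uses $O(k\log^3v)$ bits for any prescribed inverse-polynomial error~\cite{AGM,JST}.
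\end{itemize}

\subsection{A finishing pass}

In a \emph{random $2$-out subgraph}, every nonisolated vertex makes two independent uniform picks among its incident edges.

\begin{theorem}[Chen and Chen~\cite{CC}]\label{thm:kout}
For every simple graph on $v$ vertices, the expected number of its edges joining distinct components of a random $2$-out subgraph is $O(v)$.
\end{theorem}

Let $H$ be a spanning subgraph of $G$. Call a component of $H$ \emph{heavy} if the $G$-degrees of its vertices sum to at least $2\Lambda^4$, and \emph{light} otherwise. Define
\[
 \Psi(H)=\Lambda^2\cdot\#\{\text{heavy components}\}
 +\#\{\text{edges of $G$ leaving a light component}\}.
\]

\begin{lemma}[A robust form of $2$-out sampling]\label{lem:robust}
There is an absolute constant $C$ such that, with probability $1-\exp(-v^{\Omega(1)})$, every graph $H$ obtained from a random $2$-out subgraph by discarding at most $v/\Lambda^4$ picks has $\Psi(H)\le Cv$.
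\end{lemma}
\begin{proof}
Let $H_0$ be the $2$-out subgraph and $J$ its number of inter-component edges. A heavy component with fewer than $\Lambda^2$ vertices has a vertex of degree at least $2\Lambda^2$. As $G$ is simple, at least $\Lambda^2$ edges leave that component. Hence $\Psi(H_0)\le v+3J$, which has expectation $O(v)$.

Merging two components changes the heavy count by at most one. It affects the second term of $\Psi$ only through edges incident to a light component among the two. Adding or removing one edge therefore changes $\Psi$ by at most $5\Lambda^4$. McDiarmid's inequality for the at most $2v$ independent picks gives $\Psi(H_0)\le\E\Psi(H_0)+v$, except with probability $\exp(-\Omega(v/\Lambda^8))$. Discarding picks adds at most $5v$.
\end{proof}

\begin{lemma}[One finishing pass]\label{lem:finish}
Given the degrees of $G$ and a subgraph $H$ with $O(v)$ edges and $\Psi(H)\le Cv$, one pass with $O(v\log v)$ bits finds a spanning forest with any prescribed inverse-polynomial error.
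\end{lemma}
\begin{proof}
Use a syndrome to recover the at most $Cv$ edges leaving light components. In parallel, run AGM on the at most $Cv/\Lambda^2$ heavy components. The recovered edges together with $H$ have the same components as $G$.
\end{proof}

\subsection{Obtaining the picks}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We first use truly random bits. In a \emph{trial} at a vertex, level $j\in\{0,\ldots,\Lambda\}$ selects a $2^{-j}$-sample of its potential neighbors. All levels and trials are independent.

\emph{Two passes.} For each pick, run $O(\log\Lambda)$ trials. At each level, maintain the number of selected neighbors and the sum of their labels. This takes $O(v\Lambda^2\log\Lambda)$ bits.

At a vertex of degree $d\ge1$, level $\lceil\log d\rceil$ contains exactly one neighbor with probability at least $1/(2e)$. The first trial in which this happens supplies the pick, which is uniform by symmetry. With enough trials, a pick is missing with probability at most $1/(4\Lambda^4)$. By a Chernoff bound, at most $v/\Lambda^4$ picks are missing, except with probability $\exp(-v^{\Omega(1)})$. Lemmas~\ref{lem:robust} and~\ref{lem:finish} complete the algorithm.

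\emph{Three passes.} Fix an even integer $P\ge2c+2$ and put $\kappa=P+2$. Use one trial per pick. Give each potential neighbor an independent uniform vector in $\mathbb F_2^\kappa$ at each level. In the first pass, store the sum of these vectors over the selected neighbors at each level. This takes $O(v\Lambda)$ bits.

Choose the highest level with a nonzero sum, or level $0$ if there is none. The neighbors selected at this level form the \emph{candidate set}. It is nonempty when $d\ge1$, and its law is invariant under permutations of the neighbors.

We bound the size $K$ of this set. Level $j$ selects $B_j\sim\Bin(d,2^{-j})$ neighbors, with mean $\mu_j=d2^{-j}$, and $\E B_j^P=O(\mu_j+\mu_j^P)$. A level with $\mu_j\ge\kappa$ has sum zero with probability at most $e^{-\kappa}+2^{-\kappa}\le2^{-(P+1)}$. If $\mu_j>2\kappa$, then $\lfloor\log(\mu_j/\kappa)\rfloor$ such levels lie above $j$. Independence of the levels gives
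\[
 \E K^P\le\sum_{\mu_j\le2\kappa}O(\mu_j)
 +\sum_{\mu_j>2\kappa}O(\mu_j^P)\Bigl(\frac{2\kappa}{\mu_j}\Bigr)^{P+1}=O(1).
\]
The sum of the $2v$ independent sizes thus has $P$th central moment $O(v^{P/2})$. It is $O(v)$ except with probability $O(v^{-P/2})$.

The second pass recovers all candidate sets from one syndrome, whose coordinates are the pairs (pick, neighbor). A uniform element of each set gives a random $2$-out subgraph. The third pass is Lemma~\ref{lem:finish}.

\emph{Stored randomness.} For every constant $a$, the generator of Nisan and Zuckerman~\cite{NZ} stretches $O(m)$ bits to $m^a$ bits. It works in space $O(m)$ and polynomial time, and it fools read-once branching programs of width $2^m$ with error $m^{-a}$.

Our sketches are linear, so $H$ depends only on $G$ and the random bits. For fixed $G$, consider the program that reads the bits trial by trial and computes $H$, together with the total candidate size in the three-pass case. It then checks the bound on this size and the bound $\Psi(H)\le Cv$. It stores only $H$, a constant number of vertex sets, and counters, so $m=O(v\log v)$ suffices. We may therefore draw the trial bits from this generator. The finishing pass uses independent seeds.
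\end{proof}

\section{A Matching Space Lower Bound for Two Passes}\label{sec:lower}

Let $U$ be the largest power of two not exceeding $v^{1/300}$, and put
\begin{equation}\label{eq:par}
\begin{gathered}
 g=U,\qquad B=U^{10},\qquad w=U^{26},\qquad M=U^{54},\qquad q=M^4,\\
 h=\lfloor v/(4g)\rfloor,\qquad N=gh,\qquad
 \beta=(\log U)^{-1/2},\qquad\gamma=\beta/100,\\
 \alpha=4/\ln U,\qquad L=\lfloor(\ln U)^2/8\rfloor,\qquad
 \theta_t=U^{-8}(1-\alpha)^{t-1}\quad(1\le t\le L).
\end{gathered}
\end{equation}
Then $N=\Theta(v)$, $2N+Mq\le v$, and $U^{-9}\le\theta_t\le U^{-8}$. Elements of $[M]$ are called \emph{slots}.

Besides Pinsker's inequality, we use two standard facts. If $X_1,\ldots,X_m$ are independent and $A$ is an independent uniform $k$-subset of $[m]$, then
\begin{equation}\label{eq:han}
 I(X_A;\Pi\mid A)\le\frac km\,I(X_1,\ldots,X_m;\Pi).
\end{equation}
For product distributions, comparison with the Hellinger distance gives
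\begin{equation}\label{eq:hell}
 \TV\Bigl(\prod_iP_i,\prod_iQ_i\Bigr)^2
 =O\Bigl(\sum_i\sum_x\frac{(P_i(x)-Q_i(x))^2}{P_i(x)+Q_i(x)}\Bigr).
\end{equation}

\subsection{The cluster of a single row}

In the decision version of universal relation, Alice has $E\subseteq[U]$. Bob has $E'\subsetneq E$ and a partition $(P_0,P_1)$ of $[U]\setminus E'$, with the promise that one part contains $E\setminus E'$. He must identify that part.

\begin{theorem}[Yu~\cite{Yu}]\label{thm:yu}
A public-coin one-way protocol for this problem with error at most $1/U$ on every input sends $\Omega(\log^3U)$ bits.
\end{theorem}

We also use the channel simulation of Harsha, Jain, McAllester, and Radhakrishnan~\cite{HJMR}. For any finite joint law $(X,\Pi)$, shared randomness allows a sender holding $X$ to convey an exact sample of $\Pi$ given $X$. The expected message length is at most $I+2\log(I+1)+O(1)$, where $I=I(X;\Pi)$.

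The \emph{row experiment} for a distribution $\rho$ on $[U]$ independently draws a uniform set $X\subseteq[M]$, a uniform pair of disjoint $w$-sets $C_0,C_1\subseteq[M]$, a uniform bit $\tau$, and $r\sim\rho$. It then sets
\[
 p=2Br/w,\qquad F=\text{a $p$-sample of }X\cap C_\tau,\qquad T=X\setminus F.
\]
Note that $\E[|F|\mid r]=Br$ and $p\sqrt w\le2U^{-2}$.

\begin{lemma}[One-row hardness]\label{lem:row}
There are an absolute constant $c_1>0$ and a distribution $\rho$ with the following property. Let $\Pi$ be generated from $X$ alone, with $I(X;\Pi)\le c_1\log^2U\log\log U$. Suppose $\Pi$ includes a flag $\phi$ with $\Pr(\phi=1)\ge1/2$. Then every guess $\widehat\tau$ based on $(\Pi,T,C_0,C_1,r)$ satisfies
\[
 \Pr(\phi=1,\ \widehat\tau\ne\tau)\ge2\beta.
\]
\end{lemma}
\begin{proof}
Suppose no $\rho$ works. Each admissible channel and guess has a vector of errors $\Pr(\phi=1,\widehat\tau\ne\tau\mid r)$, indexed by $r\in[U]$. These vectors form a convex set, since channels can be mixed using a coin included in $\Pi$. By the minimax theorem, one channel and guess have error at most $3\beta$ for every $r$. We turn them into a protocol contradicting Theorem~\ref{thm:yu}.

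\emph{One trial.} Alice sends $|E|$, so Bob knows $r=|E\setminus E'|$. Let $\tau$ be the correct answer, and add $E'$ to $P_0$. Public coins choose independent $m_e\sim\operatorname{Poisson}(B)$ for $e\in[U]$, uniformly random disjoint slot sets $Q_e$ of sizes $m_e$, and a fair bit for every other slot. We discard the trial in the exponentially unlikely event $\sum_em_e>2UB$.

Alice's set $X$ contains $Q_e$ if $e\in E$, avoids $Q_e$ otherwise, and follows the public bits elsewhere. Bob chooses uniform disjoint $w$-sets $C_0,C_1$, subject to $Q_e\subseteq C_j$ for $e\in P_j$. Put $F=\bigcup_{e\in E\setminus E'}Q_e$. Bob knows $T=X\setminus F$.

We compare $(C_0,C_1,T,F)$ with the row experiment for the same $r$ and $\tau$. Both laws are invariant under slot permutations and have independent fair bits outside $C_0\cup C_1$. Their distance is therefore that of the counts $(|F|,|T\cap C_0|,|T\cap C_1|)$.

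In the trial, $|F|$ is Poisson with mean $Br$. In the experiment it is $\Bin(w,p/2)$, which is within distance $p$ of this Poisson law. Given the $m_e$ in the trial, or given $|F|$ in the experiment, the other two counts are independent shifted binomials. Their numbers of terms, shifts, and means differ from those of $\Bin(w,1/2)$ by $O(UB)$, outside an exponentially unlikely event. Each is thus within $O(UB/\sqrt w)$ of $\Bin(w,1/2)$. The total distance is $O(U^{-2})$.

Alice now simulates the channel. Call the trial \emph{usable} if $\phi=1$ and her message is at most eight times the bound on its expected length. She can recognize this event. It has probability at least $1/2-1/8-O(U^{-2})\ge1/3$. Conditional on it, Bob errs with probability at most $12\beta$.

\emph{Amplification.} Put $k=\lceil C'\log U/\log\log U\rceil$ for a large absolute constant $C'$, and run $O(\log U)$ independent trials. Except with probability $1/(2U)$, at least $k$ are usable. Alice sends the positions and messages of the first $k$. Their majority errs with probability at most $2^k(12\beta)^{k/2}\le1/(2U)$. The total length is $O(c_1\log^3U)+o(\log^3U)$, a contradiction for small $c_1$.
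\end{proof}

Fix this $\rho$ for the rest of the section.

\subsection{The hard streams}

The graph has $2N$ row vertices and $Mq$ column vertices $(i,a)\in[M]\times[q]$. Other vertices stay isolated. Draw the following independently and uniformly:
\begin{itemize}
\item a \emph{payload} $y_{u,i}\in[q]$ for every row $u$ and slot $i$;
\item a set $X_u\subseteq[M]$ for every row $u$;
\item an injection $D$ from $[g]\times[h]$ into the rows;
\item a family $\mathcal C$ of disjoint $w$-sets of slots $C_{b,0},C_{b,1}$, for $b\in[g]$.
\end{itemize}
Rows in the image of $D$ are \emph{real}, and the others are \emph{dummy}. We name real rows by their indices $(b,j)$, order them lexicographically, and call $b$ their \emph{block}. Slots belonging to a member of $\mathcal C$ are \emph{active}. For each real row $u$ in block $b$, draw $\tau_u,r_u,p_u,F_u,T_u$ as in the row experiment, using $X_u,C_{b,0},C_{b,1}$ and fresh coins.

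Each block is independently \emph{normal} or \emph{special}, with equal probabilities. A special block $b$ chooses a uniform row $u_b$ of the block and a uniform step $t_b\in[L]$. It then chooses a $\theta_{t_b}p_{u_b}$-sample $R_b$ of $T_{u_b}\cap C_{b,1-\tau_{u_b}}$. Put $\widetilde T_{u_b}=T_{u_b}\setminus R_b$, and put $\widetilde T_u=T_u$ for all other real rows.

The \emph{edge of $(u,i)$} joins row $u$ to column $(i,y_{u,i})$. The stream consists of three batches, each in a canonical order.
\begin{enumerate}
\item Alice inserts the edge of every pair $(u,i)$.
\item Bob deletes the edges with $i\notin X_u$.
\item Carol deletes the edges with $u$ real and $i\in\widetilde T_u$, and those with $u$ dummy and $i\in X_u$ active. For each member of $\mathcal C$, she also inserts a path through all columns of its slots.
\end{enumerate}
The stream is legal. A real row $u$ retains the slots in $F_u$, and $u_b$ also retains $R_b$. Dummy rows retain only inactive slots.

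In a special block, put $\sigma=1-\tau_{u_b}$. Consider the columns of $C_{b,\sigma}$ together with the rows of the block having $\tau_u=\sigma$. The edges of $(u_b,i)$ with $i\in R_b$ are the only edges leaving this set. Every spanning forest contains one of them when $R_b\ne\varnothing$. Also $\Pr(R_b=\varnothing)\le e^{-U}$, since $\theta_tB\ge U$.

Suppose an algorithm with at most $2^S$ states contradicts Theorem~\ref{thm:lower}. Put $s=S/N$, so that we may assume
\begin{equation}\label{eq:assume}
 s+1\le c_1\log^2U\log\log U.
\end{equation}
Fix its coins so that it errs with probability at most $1/4$ on this distribution. Let $\Pi$ be its state after Bob's batch in the first pass. This state is a function of $(X,y)$ alone.

Let $\mathsf M$ consist of three states: after Alice's batch in the first pass, at the end of the first pass, and after Alice's batch in the second pass. Let $\mathcal A=\mathcal A(\mathsf M)$ be the set of payload arrays for which Alice's batch takes the initial state to the first of these states, and takes the second to the third. Thus $y\in\mathcal A$. Write $\Theta$ for all variables defining the instance other than $y$.

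For a real row $u$ and $R\subseteq[M]$, put
\[
 \mathcal H(u,R)=(\{u\}\times R)\cup\bigcup_{u'>u}(\{u'\}\times F_{u'}).
\]
Consider the arrays in $\mathcal A$ that agree with $y$ outside $\mathcal H(u,R)$. Call $(u,R)$ \emph{opaque} if, for every $i\in R$, less than a $q^{-1/2}$ fraction of these arrays agree with $y$ at $(u,i)$. Let $\mathcal E_b$ be the event that no special block $b'>b$ has $(u_{b'},R_{b'})$ opaque. In particular, $\mathcal E_0\subseteq\mathcal E_b$ for all $b$.

\begin{lemma}[Correct outputs rule out opacity]\label{lem:opaque}
$\Pr(\mathcal E_0)\ge3/4-o(1)$.
\end{lemma}
\begin{proof}
Let $b$ be special, with $R_b\ne\varnothing$. Condition on $\Theta$, on $\mathsf M$, and on $y$ outside $\mathcal H(u_b,R_b)$. Edges indexed by $\mathcal H(u_b,R_b)$ are never deleted, so Bob's and Carol's batches are now fixed. Hence the output is fixed, and $y$ is uniform among the arrays of $\mathcal A$ consistent with the conditioning.

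A correct output names a slot $i\in R_b$ and its payload; take the first such pair in the output. Correctness and opacity together require $y_{u_b,i}$ to equal a fixed value of conditional probability below $q^{-1/2}$. Thus $\Pr(\neg\mathcal E_0)\le1/4+g(q^{-1/2}+e^{-U})$.
\end{proof}

\subsection{What the first pass leaves unresolved}

For a real row $u$, let $\Gamma_u$ consist of $y$, $D$, and the sets $X_{u'}$ of all other real rows. Let $\Xi$ be the bit string describing $X$ on dummy rows and active slots.

\begin{lemma}[Memory shares of rows and active slots]\label{lem:share}
For every real row $u$,
\[
 I(X_u;\Pi\mid\Gamma_u)\le s,\qquad
 I(\Xi;\Pi\mid y,D,\mathcal C,X_{\rm real})\le\frac{2gw}{M}\,S.
\]
\end{lemma}
\begin{proof}
Given $y$ and the positions and sets of the other real rows, the position of $u$ is uniform among $N+1$ rows with independent sets. Given $(y,D,X_{\rm real})$, the active slots form a uniform $2gw$-subset of $[M]$, and the dummy bits of different slots are independent. Apply~\eqref{eq:han} and $H(\Pi)\le S$ in both cases.
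\end{proof}

For $u$ in block $b$, put $\Phi_u=(\Pi,\Gamma_u,T_u,C_{b,0},C_{b,1},r_u)$. Let $W_u$ be the event that the most likely value of $\tau_u$ given $\Phi_u$ is wrong, with ties broken by a fixed rule.

\begin{lemma}[Many rows are missed even when the output is correct]\label{lem:missed}
Averaged over real rows $u$,
\[
 \Pr(\mathcal E_0,\ W_u,\ \text{the block of $u$ is normal})\ge\beta/10.
\]
\end{lemma}
\begin{proof}
Let $Y$ be the fraction of real rows that lie in a normal block and satisfy $W_u$. Put $\omega=(X,y,D)$, $m(\omega)=\E[Y\mid\omega]$, and $\phi=\mathbf 1[m(\omega)<\beta]$.

For a uniform real row $u$, the tuple $(u,\Gamma_u,\Pi,\phi)$ is generated from $X_u$ independently of the rest of the row experiment. By Lemma~\ref{lem:share}, it carries at most $s+1$ bits of information about $X_u$. If $\Pr(\phi=1)\ge1/2$, then Lemma~\ref{lem:row} gives $\Pr(\phi=1,W_u)\ge2\beta$. But block types are independent of $(\phi,W_u)$, so this probability equals $2\E[\phi\,m(\omega)]<2\beta$. Hence $\Pr(m(\omega)\ge\beta)>1/2$.

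Given $\omega$, the contribution of block $b$ to $Y$ depends only on $(C_{b,0},C_{b,1})$ and that block's own coins. The pairs of sets for two blocks are within distance $4w^2/M$ of independence. Therefore $\operatorname{Var}(Y\mid\omega)\le1/g+4w^2/M=O(1/U)$. Chebyshev's inequality gives $\Pr(Y\ge\beta/2)\ge1/2-o(1)$. With Lemma~\ref{lem:opaque}, we obtain $\E[Y\mathbf 1_{\mathcal E_0}]\ge(1/4-o(1))\beta/2$.
\end{proof}

We next describe information that determines the start of the second pass. For $u$ in block $b$, let $\zeta_u$ consist of
\begin{itemize}
\item $y,\Pi,D,\mathcal C$, all $r_{u'}$, and $\widetilde T_{u'}$ for every real $u'\ne u$;
\item $(\tau_{u'},F_{u'})$ for every real $u'>u$;
\item the types of blocks $b'>b$, and $(u_{b'},t_{b'},R_{b'})$ for the special ones.
\end{itemize}
The triple $(\zeta_u,\widetilde T_u,\Xi)$ determines Alice's and Carol's batches and $\Pi$. It therefore determines $\mathsf M$, the event $\mathcal E_b$, and the opacity of $(u,R)$ for every $R$.

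Write $\Pr_b$ for the hard distribution conditioned on block $b$ being normal. Under this law, call $u$ \emph{unresolved}, an event denoted by $O_u$, if the posterior probability of the wrong label $1-\tau_u$ given $(\zeta_u,T_u)$ is at least $\gamma$.

\begin{lemma}[Missed rows are unresolved]\label{lem:unresolved}
Averaged over real rows $u$, with $b$ denoting the block of $u$,
\[
 \Pr(b\text{ is normal},\ \mathcal E_b,\ O_u)\ge2\beta/25.
\]
\end{lemma}
\begin{proof}
Work under $\Pr_b$. Given $\Phi_u$, the remaining parts of $\zeta_u$ are generated by coins independent of $\tau_u$. For $j\in\{0,1\}$, let $\pi_j=\Pr_b(\tau_u=j\mid\zeta_u,T_u)$. Then
\[
 \Pr\nolimits_b\bigl(\Pr(\tau_u=j\mid\Phi_u)\ge\tfrac12,\ \pi_j<\gamma\bigr)
 \le2\Pr\nolimits_b(\tau_u=j,\ \pi_j<\gamma)\le2\gamma.
\]
Summing over $j$ gives $\Pr_b(W_u\cap\neg O_u)\le4\gamma$. Lemma~\ref{lem:missed} now yields the bound $\beta/10-2\gamma$.
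\end{proof}

\subsection{An unresolved row may be a special row}

The next two lemmas remove the obstacles to exchanging the two labels of an unresolved row. The first concerns $\Xi$. The second concerns a few additional surviving slots.

\begin{lemma}[Active slots reveal little about a label]\label{lem:xi}
Under $\Pr_b$, the average of $I(\tau_u;\Xi\mid\zeta_u,T_u)$ over the rows of block $b$ is at most $2g^2ws/M\le U^{-4}$.
\end{lemma}
\begin{proof}
Process the block from its last row to its first. Adding $(\tau_u,F_u)$ to $(\zeta_u,T_u)$ gives the conditioning for the next row processed. By the chain rule, the sum of these terms is at most the information about $\Xi$ in $(\Pi,y,D,\mathcal C,X_{\rm real})$ and all coins of the real rows and blocks. The string $\Xi$ is independent of these variables with $\Pi$ omitted, and the coins are independent of everything else listed. Lemma~\ref{lem:share} bounds the sum by $2gwS/M$. Divide by $h=N/g$.
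\end{proof}

\begin{lemma}[A few additional slots are invisible]\label{lem:influence}
Fix a row $u$ in block $b$, a step $t$, and $\sigma\in\{0,1\}$, and put $\epsilon=\theta_tp_u$. Under $\Pr_b$, let $R$ be an $\epsilon$-sample of $T_u\cap C_{b,\sigma}$, and let $R'$ be an $\epsilon$-sample of $C_{b,\sigma}\setminus T_u$. Then
\[
 \TV\bigl((\zeta_u,\tau_u,T_u\setminus R,R),\ (\zeta_u,\tau_u,T_u,R')\bigr)=O\bigl(\sqrt{s+1}\,U^{-2}\bigr).
\]
\end{lemma}
\begin{proof}
Fix $r_u$ and $\tau_u$, and drop the subscripts $u$ and $b$. The variable $\zeta$ is generated from $(\Pi,\Gamma,\mathcal C)$ by independent coins, so we may replace it by this triple.

\emph{The influence of one slot.} For $Y\subseteq[M]$, obtain $T^Y$ from $X$ by removing a $p$-sample of $X\cap Y$. Thus $T=T^{C_\tau}$. Define $f(Y)=I(X;\Pi\mid\Gamma,T^Y)$, which lies in $[0,s]$ by Lemma~\ref{lem:share}. Viewing sets as bit vectors, for $i\notin Y$ we have
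\begin{equation}\label{eq:gain}
 f(Y\cup\{i\})-f(Y)=I(X_i;\Pi\mid\Gamma,T^{Y\cup\{i\}}).
\end{equation}
This gain does not increase as $Y$ grows. Indeed, slot $i$ is independent of the other slots, and enlarging $Y$ only degrades the observation of those slots. For a uniform $Y$ of size $w-1$ or $w$ and a uniform $i\notin Y$, the expected gain is therefore at most $s/w$.

Let $K_0$ and $K_1$ be the laws of $\Pi$ given $\Gamma$, the bits of $T^Y$ other than $i$, and $X_i=0$ or $X_i=1$, respectively. With probability $p/2$, slot $i$ belongs to $X$ but not to $T^{Y\cup\{i\}}$. The conditional law of $\Pi$ is then $K_1$, whereas an observer who does not see $X_i$ has the law $(K_0+pK_1)/(1+p)$. By Pinsker's inequality, the gain~\eqref{eq:gain} is at least $(p/2)\,\E\TV(K_0,K_1)^2$.

Now let $i$ be uniform in $C_\sigma$ and $Y=C_\tau\setminus\{i\}$. Whether or not $\sigma=\tau$, the pair $(Y,i)$ is uniform as above and independent of $(X,\Gamma,\Pi)$. Hence
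\begin{equation}\label{eq:inf}
 \E\TV(K_0,K_1)\le\sqrt{2s/(pw)}\le\sqrt{s/B}.
\end{equation}

\emph{Adding the whole set.} Let $K(T)$ be the law of $\Pi$ given $(\Gamma,\mathcal C,T)$. For $i\notin T$, we have $K(T\cup\{i\})=K_1$, while $K(T)$ is a mixture of $K_0$ and $K_1$. Add the elements of $R'$ to $T$ in slot order. By~\eqref{eq:hell}, the intermediate set just before any given slot has a law within $O(\epsilon\sqrt w)$ of that of $T$. If that slot is absent, it is added with probability $\epsilon$. The triangle inequality and~\eqref{eq:inf} give
\[
 \E\TV\bigl(K(T),K(T\cup R')\bigr)
 \le\epsilon w\bigl(\sqrt{s/B}+O(\epsilon\sqrt w)\bigr)
 =O\bigl(\sqrt{s+1}\,U^{-2}\bigr),
\]
because $\epsilon w\le2U^3$ and $\epsilon\sqrt w\le2U^{-10}$.

It remains to compare $(T\setminus R,R)$ with $(T,R')$. Given $\mathcal C$, both are product laws over slots, and they differ only on $C_\sigma$. A slot of $C_\sigma$ lies in the first set, the second set, or neither with probabilities
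\[
 \bigl(a(1-\epsilon),\ a\epsilon,\ 1-a\bigr)
 \qquad\text{and}\qquad
 \bigl(a,\ (1-a)\epsilon,\ (1-a)(1-\epsilon)\bigr),
\]
respectively, where $a\in\{1/2,(1-p)/2\}$. By~\eqref{eq:hell}, the distance is $O(p\sqrt w)=O(U^{-2})$. In the first law of the lemma, $\Pi$ is drawn from $K$ at the union of the two sets. In the second, it is drawn from $K$ at the first set. Adding the two bounds proves the claim.
\end{proof}

\begin{lemma}[Unresolved rows are rarely opaque]\label{lem:transfer}
Let $R_t^0$ be a $\theta_t$-sample of $F_u$. Averaged over real rows $u$ and steps $t\in[L]$, with $b$ denoting the block of $u$,
\[
 \Pr\nolimits_b\bigl(O_u,\ \mathcal E_b,\ (u,R_t^0)\text{ is opaque}\bigr)=O\bigl(1/(\gamma U)\bigr).
\]
\end{lemma}
\begin{proof}
Fix $u$ and $t$, and write $\zeta,T,\tau,p,\theta$ without subscripts. We compare three laws on tuples $(\zeta,T',\Xi,\sigma,R,\tau)$.
\begin{itemize}
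\item $\mathbf N$: draw from $\Pr_b$, and set $T'=T$, $\sigma=\tau$, and $R=R_t^0$.
\item $\mathbf A$: draw from $\Pr_b$, choose an independent uniform bit $\sigma$ and a $\theta p$-sample $R$ of $T\cap C_{b,\sigma}$, and set $T'=T\setminus R$.
\item $\mathbf A'$: draw $(\zeta,T,\tau)$ from $\Pr_b$ and set $T'=T$. Choose an independent uniform bit $\sigma$ and a $\theta p$-sample $R$ of $C_{b,\sigma}\setminus T$. Draw $\Xi$ from $Q(\cdot\mid\zeta,T'\cup R)$.
\end{itemize}
Here $Q(\cdot\mid\zeta,T)$ is the conditional law of $\Xi$ under $\Pr_b$, defined arbitrarily on null events. Let $\mathcal G$ be the event that $\mathcal E_b$ holds and $(u,R)$ is opaque, evaluated from $(\zeta,T',\Xi,R)$. Let $O$ be the event that $\Pr_b(\tau=1-\sigma\mid\zeta,T=T')\ge\gamma$. Our goal is to bound $\mathbf N(O\cap\mathcal G)$.

\emph{The special law.} Conditioned on $\sigma\ne\tau$, the law $\mathbf A$ is exactly the hard distribution given that $b$ is special with row $u$ and step $t$. The events
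\[
 \{b\text{ is special},\ \mathcal E_b,\ (u_b,R_b)\text{ is opaque}\},\qquad b\in[g],
\]
are disjoint. Hence $\mathbf A(\mathcal G,\sigma\ne\tau)$ has average at most $1/g$ over $u$ and $t$.

\emph{Exchanging the labels.} In $\mathbf A$, replace $\Xi$ by a sample from $Q(\cdot\mid\zeta,T)$, where $T=T'\cup R$. By Lemma~\ref{lem:xi} and Pinsker's inequality, this changes the law by $O(U^{-2})$ on average. Lemma~\ref{lem:influence} and~\eqref{eq:assume} then show that $\eta=\TV(\mathbf A,\mathbf A')$ has average $O(1/U)$.

Under $\mathbf A'$, the variables $(\sigma,R,\Xi)$ are independent of $\tau$ given $(\zeta,T')$. Therefore $\gamma\,\mathbf A'(O\cap\mathcal G)\le\mathbf A'(\mathcal G,\sigma\ne\tau)$, and
\begin{equation}\label{eq:swap}
 \mathbf A(O\cap\mathcal G)\le\bigl(\mathbf A(\mathcal G,\sigma\ne\tau)+2\eta\bigr)/\gamma.
\end{equation}

\emph{The normal law.} Compare $\mathbf N$ with $\mathbf A$ conditioned on $\sigma=\tau$. They differ only in how the slots of $X_u\cap C_{b,\tau}$ are divided among $T'$, $R$, and the remainder. The respective probabilities are
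\[
 \bigl(1-p,\ p\theta,\ p(1-\theta)\bigr)
 \qquad\text{and}\qquad
 \bigl((1-p)(1-p\theta),\ (1-p)p\theta,\ p\bigr).
\]
By~\eqref{eq:hell}, the squared distance is $O(wp\theta^2+wp^3\theta)=O(U^{-5})$. Thus $\mathbf N(O\cap\mathcal G)\le2\mathbf A(O\cap\mathcal G)+O(U^{-2})$. Averaging~\eqref{eq:swap} proves the lemma.
\end{proof}

\subsection{Charging the second pass}

It remains to extract information from the unresolved rows. We use the adaptive encoding method of Kapralov et al.~\cite{KNPWWY}, in a form with independent sampling.

\begin{lemma}[Adaptive sampling]\label{lem:density}
Fix a finite set $F$, and let $R^{(1)}$ be a $\theta_1$-sample of it. At step $t$, remove at most one element of $R^{(t)}$, chosen by any rule depending on the past. Let $R^{(t+1)}$ be a $(1-\alpha)$-sample of the rest. Then, for every $t\le L$, the law of $R^{(t)}$ is pointwise at most $\sqrt U$ times the law of a $\theta_t$-sample of $F$.
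\end{lemma}
\begin{proof}
Fix $t$ and $A\subseteq F$. For $j\le t$, put $a_j=(1-\alpha)^{t-j}$ and
\[
 \varphi_j(R)=\mathbf 1[A\subseteq R]\,a_j^{|A|}(1-a_j)^{|R\setminus A|}.
\]
This is the probability that sampling alone turns $R$ at step $j$ into $A$ at step $t$. Sampling preserves its expectation from one step to the next. Removing one element at a step $j<t$ multiplies it by at most $1/(1-a_j)$. The product of these factors is at most
\[
 \exp\Bigl(\sum_{k\ge1}-\ln(1-e^{-\alpha k})\Bigr)
 \le\exp\Bigl(\frac1\alpha\int_0^\infty-\ln(1-e^{-x})\,dx\Bigr)
 =U^{\pi^2/24}\le\sqrt U.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $y^{(u)}$ be the payloads indexed by $\{u\}\times F_u$. Let $\overline y^{(u)}$ be all payloads except the $y^{(u')}$ with $u'\ge u$. The array $y$ is uniform and independent of $\Theta$, and $\mathsf M$ has entropy at most $3S$. The chain rule gives
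\begin{equation}\label{eq:chain}
 3S\ge\sum_{u\text{ real}}\Bigl(\E|F_u|\log q-H\bigl(y^{(u)}\mid\mathsf M,\Theta,\overline y^{(u)}\bigr)\Bigr).
\end{equation}

We encode $y^{(u)}$ for a decoder who knows the conditioning variables and shares fresh sampling coins. Run the process of Lemma~\ref{lem:density} on $F_u$. Write each payload explicitly when sampling discards its slot, and write the remaining payloads at the end.

At step $t$, the decoder knows $\mathcal A$ and all payloads outside $\mathcal H(u,R^{(t)})$. Write one bit indicating whether $(u,R^{(t)})$ is opaque. If it is not, let $i\in R^{(t)}$ be the first slot witnessing this. The payload $y_{u,i}$ belongs to a list of at most $\sqrt q$ values that the decoder can compute. Write $i$ and the position in this list, and remove $i$. This saves
\[
 \log q-\log M-\tfrac12\log q=\tfrac14\log q
\]
bits. The code is prefix-free. If $J_u$ counts the nonopaque steps, the term for $u$ in~\eqref{eq:chain} is therefore at least $\frac14\log q\cdot\E J_u-L$.

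Apply Lemma~\ref{lem:density} conditionally on the entire instance. With $b$ denoting the block of $u$, we obtain
\[
 \E J_u\ge\sum_{t=1}^L\Bigl(\Pr(b\text{ is normal},\mathcal E_b,O_u)
 -\sqrt U\,\Pr\nolimits_b\bigl(O_u,\mathcal E_b,(u,R_t^0)\text{ is opaque}\bigr)\Bigr).
\]
By Lemmas~\ref{lem:unresolved} and~\ref{lem:transfer}, the average over $u$ is at least
\[
 L\Bigl(\frac{2\beta}{25}-O\Bigl(\frac1{\gamma\sqrt U}\Bigr)\Bigr)\ge\frac{\beta L}{20}.
\]
Substitution in~\eqref{eq:chain} yields
\[
 3s\ge L\Bigl(\frac{\beta\log q}{80}-1\Bigr)=\Omega(\log^{5/2}U),
\]
contradicting~\eqref{eq:assume}. Hence $S=\Omega(N\log^2U\log\log U)=\Omega(v\log^2v\log\log v)$.
\end{proof}

\appendix
\section{Detailed Comparison with Prior Work}\label{sec:prior}

\paragraph{Sampling followed by contraction.}
Shrinking the number of components by a polylogarithmic factor before applying AGM goes back to congested-clique algorithms~\cite{HPPSS,GP,JN}. Holm, King, Thorup, Zamir, and Zwick propose collecting the inter-component edges of a $k$-out sample~\cite{HKTZZ}. They observe that their conjecture for constant $k$ would give a simple MapReduce algorithm with $O(v)$ words per machine. Chen and Chen prove that conjecture~\cite{CC}, and Theorem~\ref{thm:upper} depends on their result.

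In those distributed models, a vertex can inspect its own neighborhood, whereas a stream with deletions must pay for sampling it. Our choice of a sampling level in a separate pass follows the two-round universal-relation protocol of Jowhari, Sa\u{g}lam, and Tardos~\cite{JST}. The additions here are the moment bound that allows all samples to share one syndrome, and the concentration argument of Lemma~\ref{lem:robust}.

\paragraph{Space lower bounds.}
The reduction from rows of a bipartite graph to universal relation is due to Nelson and Yu~\cite{NY}, and Chao et al.\ refine it for all confidence levels~\cite{CCMW}. Lemma~\ref{lem:density} is a version of the density estimate in~\cite{KNPWWY,NY,CCMW}. Yu's hardness of the decision problem~\cite{Yu} is used as a black box. The device of making one side of the graph small, so that its messages are negligible per row, comes from the distributed lower bounds in~\cite{NY,Yu}.

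A streaming state is not divided into vertex messages. The hidden dummy rows and active slots of Lemma~\ref{lem:share} supply a substitute for that division. The main new step is Lemma~\ref{lem:transfer}, which converts uncertainty about a cluster after the first pass into a high-confidence recovery obligation for the second.

Multi-pass lower bounds of a different kind are known for minimum spanning trees in dynamic streams~\cite{AKZ}. They rely on edge weights and do not apply to unweighted spanning forests.

\end{document}
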